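\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Second order corrections in general environments]{Second order corrections for random walks in general space-time random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

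\begin{abstract}
We consider a nearest neighbour random walk on $\Z$ whose transition probabilities are i.i.d.\ in space and time, with an arbitrary non-deterministic, uniformly elliptic law. At every atypical velocity we determine, up to multiplicative constants, the size of the second order correction to the quenched large deviation principle, in terms of the rate function alone. The correction is at least of order $t^{1/3}$ at almost every velocity, and at most of order $t^{1/3}$ for almost every slope of the rate function. Where the rate function has non-degenerate curvature, the logarithm of the quenched tail probability has variance of order $t^{2/3}$, and the maximum of exponentially many walkers fluctuates on the scale $t^{1/3}$. No exact solvability is used. The proofs rest on a comparison of the free energy profile with a simple random walk, obtained by inserting a column of the environment along a competition interface.
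\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

Let a walker on $\Z$ use transition probabilities that are redrawn independently at each site and each time. Given the environment, its position obeys a large deviation principle with a deterministic rate function \cite{RSY}. Barraquand and Corwin \cite{BC} discovered that the model is exactly solvable when the transition probabilities are Beta distributed. For the uniform law and a range of velocities, they proved that the correction to the large deviation principle has order $t^{1/3}$ and Tracy-Widom statistics. They predicted the same behaviour for general laws, as an instance of KPZ universality.

This paper finds the size of the correction for every uniformly elliptic law and every atypical velocity. The answer is the one suggested by the usual scaling argument. A displacement of the endpoint by $\ell$ has a deterministic cost, read from the rate function, and a random reward of order $\sqrt{\ell}$. The correction is the common value of the two when they balance. In particular it has order $t^{1/3}$ exactly when the rate function has non-degenerate curvature.

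The difficulty is to show that the reward has order $\sqrt\ell$. In solvable models this comes from an explicit stationary measure of product form, and a general environment has none. We obtain it from an exact identity. If the starting points of the walk are cut into two groups and the groups are moved apart by one site, the mean free energy increases by a sum of Jensen gaps collected along the competition interface. This sum is comparable to the quadratic variation of a bounded martingale.

Our results stop short of the full prediction of \cite{BC} in two respects. We do not identify the limiting distribution, and we do not prove that the curvature of the rate function is non-degenerate.

\section{Definitions and main results}

\subsection{Random walk in a space-time i.i.d.\ environment}

\begin{definition}
Let $(B_{x,t})_{x\in\Z,\,t\geqslant0}$ be i.i.d.\ random variables which are not almost surely constant and take values in $[\kappa,1-\kappa]$ for some $\kappa>0$. Given this environment, $(X_t)_{t\geqslant 0}$ is the Markov chain started from $0$ that jumps by $+1$ with probability $B_{X_t,t}$ and by $-1$ otherwise. We write $\sP,\sE$ for the law of the walk, $\PP,\EE$ for the law of the environment, and $\|\cdot\|_p$ for the norm of $L^p(\PP)$.
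\end{definition}

Put $P(t,x)=\sP(X_t\geqslant x)$, and let $\bar v=2\EE B_{0,0}-1$ be the drift. For $\bar v<v<1$, set
\[
I(v)=-\lim_{t\to\infty}\frac1t\,\EE\log P(t,vt).
\]
The limit exists (Section \ref{sec:rows}), and it is the quenched rate function of \cite{RSY}. Velocities below $\bar v$ are covered by exchanging $B$ and $1-B$.

\subsection{The size of the correction}

Fix a compact interval $V\subset(\bar v,1)$, and $\delta>0$ such that $V+[-\delta,\delta]\subset(\bar v,1)$. For $v\in V$ define
\begin{equation}\label{eq:scale}
\begin{aligned}
\mathcal D_{t,v}(\ell)&=t\big[I(v+\ell/t)+I(v-\ell/t)-2I(v)\big],\\
\ell_t(v)&=\sup\big\{\ell\in[0,\delta t]:\ \mathcal D_{t,v}(\ell)\leqslant\sqrt\ell\,\big\}.
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:main}
The function $I$ is continuously differentiable on $(\bar v,1)$. For every $p\geqslant2$ there are constants $c,C,t_0>0$ such that, for all $t\geqslant t_0$ and all $v\in V$,
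\[
c\sqrt{\ell_t(v)}\ \leqslant\ -\EE\big[\log P(t,vt)+tI(v)\big]\ \leqslant\ \big\|\log P(t,vt)+tI(v)\big\|_p\ \leqslant\ C\sqrt{\ell_t(v)}.
\]
\end{theorem}

No assumption on $I$ is made here. Convexity of $I$ already brings out the exponent $1/3$.

\begin{corollary}\label{cor:third}
Write $\mathcal C_t(v)=\log P(t,vt)+tI(v)$, and let $p\geqslant2$.
\begin{enumerate}
\item For almost every $v\in(\bar v,1)$, one has $\limsup_{t\to\infty}t^{-1/3}\,\EE\,\mathcal C_t(v)<0$.
\item For almost every $\lambda$ in the range of $I'$, there is a unique $v$ with $I'(v)=\lambda$, and it satisfies $\limsup_{t\to\infty}t^{-1/3}\|\mathcal C_t(v)\|_p<\infty$.
\item For any $v$, one has $\|\mathcal C_t(v)\|_p\asymp t^{1/3}$ as $t\to\infty$ if and only if $I(v+r)+I(v-r)-2I(v)\asymp r^2$ as $r\to0$.
\end{enumerate}
\end{corollary}

\subsection{Fluctuations and extreme walkers}

We say that $I$ has \emph{non-degenerate curvature} at $v$ if
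\begin{equation}\label{eq:curv}
I(v+r)-I(v)-I'(v)r\asymp r^2\qquad\text{as }r\to0 .
\end{equation}
This holds whenever $I''(v)$ exists and is positive. At such velocities the correction remains random on its own scale.

\begin{theorem}\label{thm:variance}
Assume \eqref{eq:curv} at $v\in(\bar v,1)$. There are $c,C>0$ such that, for all large $t$ and all $|x-vt|\leqslant\sqrt t$,
\[
\sup_{z\in\mathbb R}\ \PP\big(|\log P(t,x)-z|\leqslant ct^{1/3}\big)\leqslant1-c
\qquad\text{and}\qquad
ct^{2/3}\leqslant\Var\log P(t,x)\leqslant Ct^{2/3}.
\]
\end{theorem}

The next statement extends to general environments the scale found in \cite{BC} for the maximum of independent walkers.

\begin{corollary}\label{cor:max}
Assume \eqref{eq:curv} at $v$. Let $\mathcal M_t$ be the largest position at time $t$ among $\lfloor e^{tI(v)}\rfloor$ walkers that move independently in one environment. Under the joint law of the environment and the walkers, the family $(\mathcal M_t-vt)/t^{1/3}$ is tight, and none of its limits along sequences $t\to\infty$ is a constant.
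\end{corollary}

\begin{remark}
As far as we can prove, the measure $I''$ could be singular. In that case the sets of velocities in parts (1) and (2) of Corollary \ref{cor:third} need not intersect. Part (3) shows that a curvature condition is necessary for the cube-root scale, and is not an artefact of the proof.
\end{remark}

\subsection{Comparison with a simple random walk}

Record the walk by its numbers $(i,k)$ of right and left steps, and put $\omega_{i,k}=B_{i-k,i+k}$. From $(i,k)$ it moves to $(i+1,k)$ with probability $\omega_{i,k}$, and to $(i,k+1)$ otherwise. We extend $\omega$ to an i.i.d.\ family on $\Z\times\Z_{\geqslant0}$ and call $\Z\times\{k\}$ the row $k$. Let $R_k$ be the first coordinate at which the walk enters row $k$. We write $\sP_x$ for the law of the walk started at $(x,0)$.

Let $\theta_c=-\EE\log\omega_{0,0}$. For $0<\theta<\theta_c$, the \emph{free energy profile} is
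\[
\beta_n(y)=\log\sE_y\big[e^{\theta R_n}\big]-\log\sE_0\big[e^{\theta R_n}\big]-\theta y,\qquad y\in\Z .
\]
Let $S$ be a two-sided simple symmetric random walk with $S(0)=0$. We denote expectation over $S$ by $\mathbf E$.

\begin{theorem}\label{thm:comparison}
Let $\Theta\subset(0,\theta_c)$ be compact. There are $\eta_-,\eta_+>0$ such that, for every $\theta\in\Theta$ and every non-zero measure $\mu$ on $\Z$ with finite support,
\begin{align}
\sup_{n\geqslant1}\ \EE\log\sum_y\mu(y)e^{\beta_n(y)}&\leqslant\mathbf E\log\sum_y\mu(y)e^{\eta_+S(y)},\label{eq:upper}\\
\liminf_{n\to\infty}\ \EE\log\sum_y\mu(y)e^{\beta_n(y)}&\geqslant\mathbf E\log\sum_y\mu(y)e^{\eta_-S(y)}.\label{eq:lower}
\end{align}
\end{theorem}

These inequalities have the form of the Slepian and Sudakov-Fernique comparisons. In our proofs they take the place of the stationary measure.

\subsection{Relation to earlier work}

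The Tracy-Widom theorem of \cite{BC} was extended to other Beta parameters in \cite{Kor,OPR}, and the wandering exponent of the Beta walk was found in \cite{BRS}. Our ellipticity assumption excludes the Beta laws themselves. For general laws, the known results concern regimes in which a parameter degenerates. The KPZ equation appears at distance $t^{3/4}$ from the mean \cite{DDP,Par}. Tracy-Widom limits are known for velocities tending to the extreme one \cite{GRSZ}, and for weak disorder close to a Beta law \cite{OPR}.

For non-solvable polymers and first passage percolation with fixed disorder, the published fluctuation bounds that we know are far from the conjectured order. They include the lower bound $n^{1/8}$ of \cite{NP}, the logarithmic improvement on $n^{1/2}$ of \cite{AZ}, and the improvement of \cite{BSS} for rotationally invariant models. Differentiability of planar limit shapes was obtained recently, by other methods, in \cite{OAI,JRS}.

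Several ingredients below have precedents. Competition interfaces come from \cite{FP}, and their positive temperature version from \cite{GRSY}. Identities between a variance and a transversal displacement, and the use of path crossing to compare increments, are the basis of the coupling method for solvable models \cite{BCS,Sep}. The closest relatives of our Proposition \ref{prop:insertion} are the Gaussian integration by parts arguments of \cite{GQ} for the KPZ equation and of \cite{RSZZ} for the O'Connell-Yor polymer. The latter expresses the derivative of a covariance through a meeting probability. Proposition \ref{prop:insertion} replaces these identities by two-sided bounds which need only an i.i.d.\ environment.

\subsection*{Outline of the paper}
Section \ref{sec:rows} collects elementary facts. In Section \ref{sec:insertion} we prove the insertion estimate and Theorem \ref{thm:comparison}. Section \ref{sec:mgf} bounds the fluctuations of the generating function of $R_n$. Theorem \ref{thm:main} and Corollary \ref{cor:third} are proved in Section \ref{sec:size}, and Theorem \ref{thm:variance} and Corollary \ref{cor:max} in Section \ref{sec:random}. The constants $c,C>0$ may change from line to line. They may depend on the law of the environment, on $p$, and on the compact sets of velocities and parameters $\theta$ in use.

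\section{The walk row by row}\label{sec:rows}

Put $T_n(x,y)=\sP_x(R_n\geqslant y)$ and $f_n(m)=\EE\log T_n(0,m)$. Counting right steps gives
\begin{equation}\label{eq:PT}
P(t,x)=T_n(0,m),\qquad m=\lceil (t+x)/2\rceil,\quad n=t+1-m .
\end{equation}

\subsection{Path crossing and duality}

For $g,g':\Z\to[0,\infty)$, write $g\preceq g'$ if $g(y)g'(y')\geqslant g(y')g'(y)$ for all $y<y'$.

\begin{lemma}\label{lem:crossing}
If $x<x'$ and $g\preceq g'$, then
\[
\sE_x[g(R_n)]\,\sE_{x'}[g'(R_n)]\geqslant\sE_{x'}[g(R_n)]\,\sE_x[g'(R_n)].
\]
\end{lemma}

\begin{proof}
Let $y<y'$. A path from $x$ with $R_n=y'$ and a path from $x'$ with $R_n=y$ have a common site. Exchanging their continuations after the first such site shows that
\[
\sP_x(R_n=y)\sP_{x'}(R_n=y')\geqslant\sP_x(R_n=y')\sP_{x'}(R_n=y).
\]
The Cauchy-Binet formula concludes.
\end{proof}

In particular $\sE_x[g(R_n)]$ increases with $x$ when $g$ is increasing. Combining this with a first step to the right, we get
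\begin{equation}\label{eq:lip}
\kappa\,T_n(x+1,y)\leqslant T_n(x,y)\leqslant T_n(x+1,y).
\end{equation}
The lemma also gives $T_n(0,m)T_n(1,m+1)\geqslant T_n(0,m+1)T_n(1,m)$. By translation invariance, $f_n$ is therefore concave.

\begin{lemma}\label{lem:duality}
Let $\tilde T_n$ be computed in the environment $\tilde\omega_{i,k}=\omega_{-i-1,n-1-k}$, $0\leqslant k<n$. Then $T_n(x,y)=\tilde T_n(-y,-x)$ for all $x,y$.
\end{lemma}

\begin{proof}
Fix $x$ and put $F(y,k)=\sP_x(R_k\geqslant y)$. The walk visits $(y,k)$ with probability $F(y,k+1)-F(y+1,k)$. Hence
\[
F(y+1,k+1)=\omega_{y,k}F(y,k+1)+(1-\omega_{y,k})F(y+1,k).
\]
So $(i,k)\mapsto F(-i,n-k)$ is a bounded harmonic function for the walk in $\tilde\omega$. It equals $\one_{i\geqslant-x}$ on row $n$, and the claim follows.
\end{proof}

\subsection{The generating function}

For a horizon $n$ and $0\leqslant k\leqslant n$, let $Z_k(i)$ be the expectation of $e^{\theta(R_n-i)}$ for the walk started at $(i,k)$. Thus $Z_n\equiv1$, $\beta_n(y)=\log (Z_0(y)/Z_0(0))$, and
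\[
Z_k(i)=e^\theta\omega_{i,k}Z_k(i+1)+(1-\omega_{i,k})Z_{k+1}(i).
\]
The walk from $(i+1,k)$ enters row $k+1$ to the right of $i$. Hence $r_{i,k}=Z_{k+1}(i)/(e^\theta Z_k(i+1))$ lies in $(0,1]$. It does not depend on $\omega_{i,k}$, and
\begin{equation}\label{eq:ratio}
\frac{Z_k(i)}{Z_k(i+1)}=e^\theta\big(1-(1-r_{i,k})(1-\omega_{i,k})\big)\in[\kappa e^\theta,e^\theta].
\end{equation}

Set $h_n(\theta)=\log Z_0(0)\geqslant0$ and $\Lambda_n(\theta)=\EE h_n(\theta)$. Since $\theta<\theta_c$, there is $\gamma\in(0,1]$ with $e^{\gamma\theta}\EE\omega_{0,0}^\gamma<1$. Summing the $\gamma$-th powers of the path weights gives
\begin{equation}\label{eq:fractional}
\EE\, e^{\gamma h_n(\theta)}\leqslant C^n .
\end{equation}
So $h_n(\theta)$ has moments of all orders. By Jensen's inequality $\Lambda_n$ is superadditive in $n$, and $\Lambda=\lim_n\Lambda_n/n=\sup_n\Lambda_n/n$ is finite and convex on $(0,\theta_c)$.

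Monotonicity in the starting point gives $f_{n+n'}(m+m')\geqslant f_n(m)+f_{n'}(m')$. Together with \eqref{eq:lip}, this shows that $J(\rho)=-\lim_n f_n(\lfloor\rho n\rfloor)/n$ exists for $\rho\geqslant0$, is convex and Lipschitz, and satisfies $f_n(m)\leqslant-nJ(m/n)$. By \eqref{eq:PT},
\begin{equation}\label{eq:IJ}
I(v)=\frac{1-v}{2}\,J\Big(\frac{1+v}{1-v}\Big).
\end{equation}
Put $\bar\rho=(1+\bar v)/(1-\bar v)$.

\begin{lemma}\label{lem:legendre}
For $0<\theta<\theta_c$ one has $\Lambda(\theta)=\sup_{\rho\geqslant0}(\theta\rho-J(\rho))$. Every subgradient of $J$ at a point $\rho>\bar\rho$ belongs to $(0,\theta_c)$.
\end{lemma}

\begin{proof}
The inequality $\geqslant$ follows from $e^{h_n(\theta)}\geqslant e^{\theta m}T_n(0,m)$. For the converse, take $\theta'\in(\theta,\theta_c)$ and write
\[
e^{h_n(\theta)}\leqslant\sum_{0\leqslant m\leqslant Kn}e^{\theta m}T_n(0,m)+e^{h_n(\theta')-(\theta'-\theta)Kn}.
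\]
The sum is at least $1$. For large $K$, the last term adds $O(1)$ to the expected logarithm, by \eqref{eq:fractional}.

Apply \eqref{eq:lip} at the site where the walk first reaches column $i$. It shows that changing this column changes $\log T_n(0,m)$ by at most $\log(1/\kappa)$. Only $m$ columns matter, so Azuma's inequality gives
\[
\EE\max_{m\leqslant Kn}\big(\log T_n(0,m)-f_n(m)\big)=O(\sqrt{n\log n}).
\]
This proves the formula.

For $\rho>\bar\rho$, Jensen's inequality and Cram\'er's theorem for the averaged walk give $J(\rho)>0=J(0)$. So the subgradients are positive. Jensen's inequality, applied to the $m$ paths that reach column $m$ in row $1$, gives $f_2(m)\geqslant\log m-\theta_cm-C$. Hence $J(m/2)-\theta_cm/2\to-\infty$, and no subgradient can be $\theta_c$ or more.
\end{proof}

\section{Inserting a column along the competition interface}\label{sec:insertion}

Fix $n\geqslant1$, and $\theta$ in a compact set $\Theta\subset(0,\theta_c)$. Give the edge from $(i,k)$ to $(i+1,k)$ the weight $e^\theta\omega_{i,k}$, and the edge from $(i,k)$ to $(i,k+1)$ the weight $1-\omega_{i,k}$. Then $Z_k(i)$ is the total weight of the paths from $(i,k)$, stopped on entering row $n$.

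For a finitely supported measure $\mu$ on row $0$, put $Z(\mu)=\sum_y\mu(y)Z_0(y)$. Let $\sQ_\mu$ be the probability measure on paths which is proportional to $\mu(R_0)$ times the weight of the path. We write $\sQ_x$ when $\mu=\delta_x$, and $\sQ_x^\theta$ when $\theta$ needs to be displayed. All the measures $\sQ_\mu$ describe the same Markov chain, with different initial laws.

\subsection{The insertion estimate}

Let $\mu$ and $\nu$ be non-zero and finitely supported, in $(-\infty,x]$ and in $[x,\infty)$ respectively. Let $\mm(\mu,\nu)$ be the probability, given $\omega$, that two independent paths with laws $\sQ_\mu$ and $\sQ_\nu$ have a common site. Call their endpoints $R$ and $R'$. If the paths do not meet then $R<R'$, and if they do then $R$ and $R'$ are exchangeable. Therefore
\begin{equation}\label{eq:meet}
1-\mm(\mu,\nu)=\sQ_\mu\otimes\sQ_\nu(R<R')-\sQ_\mu\otimes\sQ_\nu(R>R').
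\end{equation}

\begin{proposition}\label{prop:insertion}
Let $\nu^+$ be the translate of $\nu$ by $+1$, and let $\pi=Z(\mu)/Z(\mu+\nu)$. Then
\[
c\,\EE\big[\pi(1-\pi)\mm(\mu,\nu)\big]\leqslant\EE\log Z(\mu+\nu^+)-\EE\log Z(\mu+\nu)\leqslant C\,\EE\big[\pi(1-\pi)\mm(\mu,\nu)\big].
\]
The constants depend only on $\Theta$ and on the law of the environment.
\end{proposition}

\begin{proof}
\textbf{Step 1: the interface.} Write $Z=Z(\mu+\nu)$. Among the paths started from $\mu+\nu$, let $a(i,k)$ be the total weight of those arriving at $(i,k)$ by a horizontal edge. Let $b(i,k)$ be the total weight of those arriving by a vertical edge. The initial masses on row $0$ are counted in $b$, except that $\mu(x)$ is counted in $a(x,0)$.

Using independent coins, define a path $(\zeta_N)_{N\geqslant0}$ with $\zeta_0=(x,0)$. From $\zeta_N=(i,k)$ with $k<n$, it moves to $(i+1,k)$ with probability $a/(a+b)$ and to $(i,k+1)$ otherwise, where $a=a(i,k)$ and $b=b(i,k)$. It moves up if $a+b=0$, and it stays forever at the site where it enters row $n$.

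When $\zeta_N=(i,k)$, set
\[
M_N=\sum_{j\geqslant i}b(j,k)Z_k(j),\qquad M_N^+=\sum_{j\geqslant i}b(j,k)Z_k(j+1),\qquad L_N=Z-M_N .
\]
For $k<n$, sorting the remaining paths by how they cross row $k$ gives
\begin{equation}\label{eq:L}
L_N=\sum_{j<i}b(j,k+1)Z_{k+1}(j)+aZ_k(i).
\end{equation}
Let $\mathcal G_N$ be generated by $\zeta_0,\dots,\zeta_N$, by the rows below $k$, and by $(\omega_{j,k})_{j<i}$. Given $\mathcal G_N$, the other variables $\omega$ are still i.i.d.\ with their original law. All the coefficients $a$ and $b$ in the last two displays are $\mathcal G_N$-measurable.

\smallskip
\textbf{Step 2: a martingale.} A horizontal move adds $bZ_k(i)$ to $L_N$, and a vertical move subtracts $aZ_k(i)$. Given $\omega$, the process $\pi_N=L_N/Z$ is thus a martingale in $[0,1]$ started from $\pi$. Its increments have conditional variance
\[
q_N=ab\,Z_k(i)^2/Z^2 ,
\]
with the convention $q_N=0$ once $k=n$.

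Let $\xi$ be the column where $\zeta$ enters row $n$, with $\xi=\infty$ if it never does. In the latter case $\zeta$ runs to infinity within one row, and $M_N\to0$ as the tail of a convergent series. In both cases $\pi_\infty=\sQ_{\mu+\nu}(R_n<\xi)$.

Write $b(y,n)=W(y)=W^\mu(y)+W^\nu(y)$, according to the measure from which the path starts. The same martingale, restricted to paths with $R_n=y$, shows that given $\omega$ the event $\{\xi>y\}$ has probability $W^\mu(y)/W(y)$. The mean of $\pi_\infty(1-\pi_\infty)$ over the coins is therefore
\[
\frac1{Z^2}\sum_{y<y'}\big(W^\mu(y)W^\nu(y')-W^\nu(y)W^\mu(y')\big)=\pi(1-\pi)\big(1-\mm(\mu,\nu)\big),
\]
by \eqref{eq:meet}. With $\EE$ now including the coins, we conclude that
\begin{equation}\label{eq:qv}
\sum_{N\geqslant0}\EE\, q_N=\EE\big[\pi(1-\pi)\mm(\mu,\nu)\big].
\end{equation}

\smallskip
\textbf{Step 3: moving the inserted column.} Put $\hat Z_N=L_N+M_N^+$, so that $\hat Z_0=Z(\mu+\nu^+)$. By \eqref{eq:ratio}, the ratio $\hat Z_N/Z$ lies in $[c,C]$. It tends to $1$, since either $\zeta$ reaches row $n$, where $M_N^+=M_N$, or $M_N^+\leqslant CM_N\to0$. Hence $\EE\log\hat Z_N\to\EE\log Z$.

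Suppose $k<n$, and write $d=Z_k(i)-Z_k(i+1)$. The sum $\hat Z_N$ contains the two terms $aZ_k(i)+bZ_k(i+1)$. Moving the whole mass $a+b$ to one of these two sites gives
\[
\hat Z^{\to}=\hat Z_N+bd,\qquad\hat Z^{\uparrow}=\hat Z_N-ad .
\]
Both lie in $[cZ,CZ]$. After a horizontal move of $\zeta$, we have $\hat Z_{N+1}=\hat Z^\to$.

We claim that after a vertical move, $\hat Z_{N+1}$ has the same law as $\hat Z^\uparrow$ given $\mathcal G_N$. Put $b'(i)=a+b$, and $b'(j)=b(j,k)$ for $j>i$. Let $L'=\sum_{j<i}b(j,k+1)Z_{k+1}(j)$. Expanding along row $k$, we find
\begin{align*}
\hat Z^\uparrow&=L'+\sum_{i\leqslant j\leqslant l}b'(j)\,e^{\theta(l-j)}\,\omega_{j+1,k}\cdots\omega_{l,k}\,(1-\omega_{l+1,k})\,Z_{k+1}(l+1),\\
\hat Z_{N+1}&=L'+\sum_{i\leqslant j\leqslant l}b'(j)\,e^{\theta(l-j)}\,\omega_{j,k}\cdots\omega_{l-1,k}\,(1-\omega_{l,k})\,Z_{k+1}(l+1).
\end{align*}
The two expressions differ by a shift of the i.i.d.\ sequence $(\omega_{j,k})_{j\geqslant i}$. This sequence is independent of $L'$, $b'$ and $Z_{k+1}$, which proves the claim.

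It follows that $\EE\log\hat Z_N-\EE\log\hat Z_{N+1}=\EE\,\Delta_N$, where
\[
\Delta_N=\log\hat Z_N-\frac a{a+b}\log\hat Z^\to-\frac b{a+b}\log\hat Z^\uparrow ,
\]
and $\Delta_N=0$ if $k=n$ or $a+b=0$. Summing over $N$ gives the exact identity
\begin{equation}\label{eq:identity}
\EE\log Z(\mu+\nu^+)-\EE\log Z(\mu+\nu)=\sum_{N\geqslant0}\EE\,\Delta_N .
\end{equation}

\smallskip
\textbf{Step 4: comparing the two sums.} With the weights $a/(a+b)$ and $b/(a+b)$, the values $\hat Z^\to$ and $\hat Z^\uparrow$ have mean $\hat Z_N$ and variance $ab\,d^2$. So $\Delta_N$ is a Jensen gap, and Taylor's formula gives $\Delta_N\asymp ab\,d^2/Z^2$. By \eqref{eq:ratio}, $\Delta_N\leqslant Cq_N$.

For the opposite bound, condition on $\mathcal G_N$ and on all the variables $\omega$ except $\omega_{i,k}$. By \eqref{eq:L}, $Z$ depends on $\omega_{i,k}$ only through the term $(a+b)Z_k(i)$. As $\omega_{i,k}$ varies, both $Z_k(i)$ and $Z$ therefore change by a factor of at most $1/\kappa$. Moreover, \eqref{eq:ratio} gives
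\[
d/Z_k(i+1)=e^\theta-1-z(1-\omega_{i,k}),
\]
where $z$ does not depend on $\omega_{i,k}$. Whatever the value of $z$, the mean square of this quantity is at least
\[
(e^\theta-1)^2\,\Var(\omega_{0,0})\big/\EE(1-\omega_{0,0})^2>0 .
\]
Hence $\EE\,\Delta_N\geqslant c\,\EE\, q_N$. We conclude by comparing \eqref{eq:qv} with \eqref{eq:identity}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:comparison}}

\begin{lemma}\label{lem:coalescence}
For fixed $\mu$ and $\nu$, we have $\EE\,\mm(\mu,\nu)\to1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Given $\omega$, draw an independent arrow at each site according to the transition probabilities of $\sQ$. Follow the arrows from every point of row $0$. The resulting paths coalesce and keep their order. By \eqref{eq:ratio}, each arrow is horizontal with probability at least $\kappa$.

Let $\varrho_k$ be the density of the stationary set of points at which these paths enter row $k$. Each such point has a rightmost preimage in row $0$. So $\varrho_k$ is also the probability that the paths from $0$ and $1$ enter row $k$ at different points.

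Fix an integer $D$. The entry points whose successor is at distance more than $D$ have density at most $1/D$. Each of the others merges with its successor inside row $k$ with conditional probability at least $\kappa^D$. Hence $\varrho_{k+1}\leqslant\varrho_k-\kappa^D(\varrho_k-1/D)$, and $\varrho_n\leqslant1/D+(1-\kappa^D)^n$. So $\varrho_n\to0$.

If $\mu+\nu$ is supported in an interval of length $l$, then $\EE[1-\mm(\mu,\nu)]\leqslant l\varrho_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
For $\eta>0$,
\[
\frac12\sum_\pm\log Z(\mu+e^{\pm\eta}\nu)-\log Z(\mu+\nu)=\frac12\log\big(1+2\pi(1-\pi)(\cosh\eta-1)\big).
\]
Since $\pi(1-\pi)\leqslant1/4$, the right side lies between $2\pi(1-\pi)\log\frac{1+\cosh\eta}2$ and $\pi(1-\pi)(\cosh\eta-1)$. Choose $\eta_+$ large and $\eta_-$ small in terms of the constants of Proposition \ref{prop:insertion}. That proposition and Lemma \ref{lem:coalescence} then give
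\[
\frac12\sum_\pm\EE\log Z(\mu+e^{\pm\eta_-}\nu)-o(1)\leqslant\EE\log Z(\mu+\nu^+)\leqslant\frac12\sum_\pm\EE\log Z(\mu+e^{\pm\eta_+}\nu),
\]
where $o(1)$ tends to $0$ as $n\to\infty$.

We now argue by induction on the diameter of the support. For a single atom, both sides of \eqref{eq:upper} and \eqref{eq:lower} equal the logarithm of its mass. Any other measure can be written $\mu+\nu^+$, where $\nu^+$ is its rightmost atom. The measures $\mu+e^{\pm\eta}\nu$ have smaller diameter, and averaging over the sign adds one step to the walk $S$.
\end{proof}

By monotone convergence, \eqref{eq:upper} extends to measures with infinite support. Taking $\mu=\delta_0+\delta_r$ in \eqref{eq:lower}, and using $\EE\beta_n(r)=0$, we get
\begin{equation}\label{eq:twopoint}
\liminf_{n\to\infty}\EE|\beta_n(r)|\geqslant c\sqrt r-C .
\end{equation}

\begin{remark}
The ratio $\Delta_N/q_N$ is a local function of the environment near the point where two paths from $\mu$ and $\nu$ merge. We only use that it is of order one on average. To replace the bounds of Theorem \ref{thm:comparison} by a Brownian limit, one would have to show that its average forgets $\mu$ and $\nu$ at large scales. We have not proved this.
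\end{remark}

\section{Fluctuations of the generating function}\label{sec:mgf}

Let $\Theta\subset(0,\theta_c)$ be a compact interval, and put
\[
\delta_\theta(s)=\Lambda(\theta+s)+\Lambda(\theta-s)-2\Lambda(\theta).
\]

\begin{theorem}\label{thm:mgf}
For $p\geqslant2$, $n\geqslant1$ and $[\theta-s,\theta+s]\subset\Theta$ with $s>0$,
\[
\|h_n(\theta)-n\Lambda(\theta)\|_p\leqslant C\big(n\delta_\theta(s)+1/s\big).
\]
\end{theorem}

We need three lemmas. In all of them $\phi(x)=\log(1+e^x)$. For $0<s\leqslant\theta_c$, an exponential supermartingale shows that $\sup_y(\eta_+S(y)-s|y|)$ has an exponential tail on the scale $1/s$.

\begin{lemma}\label{lem:sup}
For $0<s\leqslant\theta_c$, the variable $\Xi_s=\log\sum_ye^{\beta_n(y)-s|y|}\geqslant0$ satisfies $\|\Xi_s\|_p\leqslant C/s$.
\end{lemma}

\begin{proof}
Let $\Xi^S_s$ be the same quantity with $\eta_+S$ in place of $\beta_n$. Since
\[
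\Xi^S_s\leqslant\sup_y\big(\eta_+S(y)-s|y|/2\big)+\log(C/s),
\]
its $L^p$ norm is at most $C/s$. Applying \eqref{eq:upper} to $e^u\delta_0+\sum_ye^{-s|y|}\delta_y$ gives $\EE(\Xi_s-u)_+\leqslant\mathbf E\,\phi(\Xi_s^S-u)$. Multiply by $u^{p-2}$ and integrate over $u>0$.
\end{proof}

\begin{lemma}\label{lem:mean}
The difference $D_n(\theta)=n\Lambda(\theta)-\Lambda_n(\theta)$ satisfies $0\leqslant D_n(\theta)\leqslant C/s+n\delta_\theta(s)/2$.
\end{lemma}

\begin{proof}
Let $q$ be the law of $R_n$ under $\sQ_0$. The rows from $n$ on are independent of $q$, so \eqref{eq:upper} gives, for every $N$,
\[
\Lambda_{n+N}-\Lambda_n-\Lambda_N\leqslant\EE\,\mathbf E\log\sum_yq(y)e^{\eta_+S(y)}=:A .
\]
Averaging over $N=n,2n,3n,\dots$ shows that $D_n\leqslant A$.

Let $y_0$ be a median of $q$, and put $\xi_\pm=\log\sum_yq(y)e^{\pm s(y-y_0)}$. Then $\xi_\pm\geqslant-\log2$, and hence $\sum_yq(y)e^{s|y-y_0|}\leqslant4e^{\xi_++\xi_-}$. By Jensen's inequality,
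\[
\log\sum_yq(y)e^{\eta_+(S(y)-S(y_0))}\leqslant\sup_y\Big(\eta_+(S(y)-S(y_0))-\frac s4|y-y_0|\Big)+\frac{\xi_++\xi_-+\log4}4 .
\]
The sum $\xi_++\xi_-$ equals $h_n(\theta+s)+h_n(\theta-s)-2h_n(\theta)$, whose mean is at most $n\delta_\theta(s)+2D_n$. Therefore $D_n\leqslant C/s+n\delta_\theta(s)/4+D_n/2$.
\end{proof}

Put $\mm_r=\mm(\delta_0,\delta_r)$ and $\sigma_p(\theta)=\|h_n(\theta)-\Lambda_n(\theta)\|_p$.

\begin{lemma}\label{lem:variance}
We have $\EE\beta_n(r)^2\leqslant Cr$ for $r\geqslant0$, and $\Var h_n(\theta)\asymp\sum_{r\geqslant0}\EE\,\mm_r$. Moreover, for any real $y_0$,
\[
\sigma_p(\theta)^2\leqslant C(1+W),\qquad\text{where }W^p=\EE\sum_y\sQ_0(R_n=y)|y-y_0|^p .
\]
\end{lemma}

\begin{proof}
Define
\[
\Psi(x)=\int_{\mathbb R}|u|^{p-2}\big(\phi(u+x)-\phi(u)-\phi'(u)x\big)\,du .
\]
Then $\Psi''(x)=\int|u|^{p-2}\phi''(u+x)\,du\asymp1+|x|^{p-2}$, and $\Psi(x)=x^2/2$ when $p=2$.

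Apply Proposition \ref{prop:insertion} with $\mu=\delta_0$ and $\nu=e^u\delta_r$. In this case $\pi(1-\pi)=\phi''(u+\beta_n(r))$, and $\mm(\mu,\nu)=\mm_r$ does not depend on $u$. Integrating against $|u|^{p-2}du$, and using $\EE\beta_n(r)=0$, gives
\[
\EE\,\Psi(\beta_n(r+1))-\EE\,\Psi(\beta_n(r))\asymp\EE\big[\Psi''(\beta_n(r))\,\mm_r\big].
\]
The shift of the environment is mixing. So as $r\to\infty$, the variable $\beta_n(r)$ converges in law and in moments to the difference of two independent copies of $h_n(\theta)$. Summing over $r$ with $p=2$ gives the first two claims.

For general $p$, we use $\|\beta_n(r)\|_p\leqslant2\sigma_p$, the bound $\mm_r\leqslant1$, and H\"older's inequality. They give
\[
\sigma_p^p\leqslant C(1+\sigma_p)^{p-2}\sum_{r\geqslant0}(\EE\,\mm_r)^{2/p}.
\]
By \eqref{eq:meet}, $\mm_r\leqslant2\,\sQ_0\otimes\sQ_r(R\geqslant R')$. The event $R\geqslant R'$ forces $R-y_0\geqslant r/2$ or $R'-r-y_0\leqslant-r/2$. By translation invariance, $\EE\,\mm_r\leqslant\min(1,C(W/r)^p)$. So the last sum is at most $C(1+W)$.
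\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mgf}]
For $|\theta'-\theta|<s$, put $s'=s'(\theta')=(s-|\theta'-\theta|)/2$. Subtracting from $\Lambda$ a supporting line at $\theta$, we see that $\delta_{\theta'}(s')\leqslant2\delta_\theta(s)$. Let
\[
\xi_\pm=h_n(\theta'\pm s')-h_n(\theta')\mp s'y_0 ,
\]
where the constant $y_0$ is chosen so that $\EE\xi_+=\EE\xi_-$. This common mean is non-negative and at most $n\delta_{\theta'}(s')/2+D_n(\theta')$. By Lemma \ref{lem:mean}, it is at most $C(n\delta_\theta(s)+1/s')$.

Chernoff's bound gives, for $u\geqslant0$,
\[
\sQ_0^{\theta'}\big(s'|R_n-y_0|\geqslant|\xi_+|+|\xi_-|+u\big)\leqslant2e^{-u}.
\]
So the quantity $W$ of Lemma \ref{lem:variance}, computed at $\theta'$, satisfies $s'W\leqslant\|\xi_+\|_p+\|\xi_-\|_p+C$. That lemma yields
\[
\sigma_p(\theta')^2\leqslant\frac C{s'}\Big(n\delta_\theta(s)+\frac1{s'}+\max_{j\in\{-1,0,1\}}\sigma_p(\theta'+js')\Big).
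\]
Let $\Sigma=\sup_{\theta'}s'(\theta')\sigma_p(\theta')$, which is finite. Since $s'(\theta'+js')\geqslant s'(\theta')/2$, multiplying the last display by $s'^2$ gives $\Sigma^2\leqslant C(sn\delta_\theta(s)+1+\Sigma)$. Hence $\sigma_p(\theta)\leqslant2\Sigma/s\leqslant C(n\delta_\theta(s)+1/s)$. Lemma \ref{lem:mean} bounds the mean.
\end{proof}

\begin{corollary}\label{cor:C1}
The function $J$ is continuously differentiable on $(\bar\rho,\infty)$. By \eqref{eq:IJ}, so is $I$ on $(\bar v,1)$.
\end{corollary}

\begin{proof}
If $J$ had a corner, Lemma \ref{lem:legendre} would make $\Lambda$ affine on a subinterval of $(0,\theta_c)$. At its midpoint, $\Var h_n$ would be bounded in $n$, by Theorem \ref{thm:mgf}. But Lemmas \ref{lem:coalescence} and \ref{lem:variance} show that $\Var h_n\to\infty$.
\end{proof}

\section{The size of the correction}\label{sec:size}

Fix a compact interval $\mathcal R\subset(\bar\rho,\infty)$, and a compact interval $\Theta\subset(0,\theta_c)$ that contains $J'(\mathcal R)$ in its interior. Write $\mathcal J(y)=nJ(y/n)$. For integers $m$ with $m/n\in\mathcal R$, set
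\[
G_m(\theta)=n\Lambda(\theta)-\theta m+\mathcal J(m)=\sup_{y\geqslant0}\big[\theta(y-m)-\mathcal J(y)+\mathcal J(m)\big].
\]
This function is convex and non-negative, and it vanishes at $J'(m/n)$.

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
Let $H\geqslant1$, and suppose that $G_m\leqslant H$ on a subinterval of $\Theta$ of length $2/H$. Then $\|\log T_n(0,m)+\mathcal J(m)\|_p\leqslant CH$.
\end{proposition}

\begin{proof}
Write $G=G_m$, $T=T_n$, and
\[
\{\theta\in\Theta:G(\theta)\leqslant H\}=[\theta_*-s,\theta_*+s],\qquad s\geqslant1/H .
\]
Let $Y(\theta)=h_n(\theta)-\theta m+\mathcal J(m)$, so that $Y-G=h_n-n\Lambda$. By Theorem \ref{thm:mgf}, $\|Y(\theta)\|_p\leqslant CH$ for $|\theta-\theta_*|\leqslant s/2$. Since $\log T(0,m)+\mathcal J(m)\leqslant Y(\theta_*)$, only the lower tail remains to be bounded.

Let $M\geqslant2$ be an integer. Call an event \emph{likely} if its complement has probability at most $CM^{-p}$. We shall show that
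\begin{equation}\label{eq:tail}
\log T(0,m)+\mathcal J(m)\geqslant-CM^2H\quad\text{is likely}.
\end{equation}
Since $p$ is arbitrary, this suffices.

\smallskip
\textbf{Step 1: some nearby starting point is good.} It is likely that $|Y|\leqslant MH$ at $\theta_*$ and at $\theta_*\pm s/2$. On this event, with $L=8MH/s$, Chernoff's bound gives $\sQ_0^{\theta_*}(|R_n-m|>L)\leqslant2e^{-2MH}\leqslant1/2$. Therefore
\[
\sum_{|x|\leqslant L}e^{-\theta_*x}\,T(0,m-x)\geqslant\tfrac12e^{-\mathcal J(m)-MH}.
\]
By Lemma \ref{lem:duality} and translation invariance, $(T(0,m-x))_x$ has the same law as $(T(x,m))_x$. So it is likely that
\begin{equation}\label{eq:good}
\sum_{|x|\leqslant L}e^{-\theta_*x}\,T(x,m)\geqslant\tfrac12e^{-\mathcal J(m)-MH}.
\end{equation}
As $\log(2L+1)\leqslant CMH$, the claim \eqref{eq:tail} will follow once we show that it is likely that
\begin{equation}\label{eq:incr}
\log T(x,m)-\log T(0,m)-\theta_*x\leqslant CM^2H\qquad\text{for all }|x|\leqslant L .
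\end{equation}

We treat $x\geqslant0$ first. If $\theta_*+10Ms\notin\Theta$, then $s\geqslant c/M$, because $[\theta_*-s,\theta_*+s]$ contains $J'(m/n)$. In that case $L\leqslant CM^2H$, and \eqref{eq:incr} follows from \eqref{eq:lip}. Assume from now on that $\theta_*+10Ms\in\Theta$.

\smallskip
\textbf{Step 2: a parameter that pushes the walk past $m$.} We now have $G(\theta_*+s)=H$. By convexity, $G(u_0)\geqslant4MH$ at $u_0=\theta_*+9Ms$. As in Borel's growth lemma, put $u_{j+1}=u_j+M^2/G(u_j)$, and stop at the first $j$ for which $G(u_{j+1})\leqslant2G(u_j)$. Until then $G(u_j)\geqslant2^j\cdot4MH$, so all the points stay below $\theta_*+10Ms$. The procedure does stop, since $G$ is bounded on $\Theta$.

Let $H'=G(u_j)\geqslant4MH$, and divide $[u_j,u_{j+1}]$ into $M$ steps of length $M/H'$. The $M-1$ second differences of $G$ at the interior points add up to at most $H'$. So at one of these points, which we call $\theta_+$, we have $n\delta_{\theta_+}(M/H')\leqslant2H'/M$. Theorem \ref{thm:mgf} gives $\|Y(\theta_+)-G(\theta_+)\|_p\leqslant CH'/M$. It is thus likely that $Y(\theta_+)\geqslant H'/2\geqslant2MH$, and that
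\begin{equation}\label{eq:push}
\sQ_0^{\theta_+}(R_n<m)\leqslant e^{Y(\theta_*)-Y(\theta_+)}\leqslant1/2 .
\end{equation}

\smallskip
\textbf{Step 3: comparing increments.} We have $\one_{y\geqslant m}\preceq e^{\theta_+y}\one_{y\geqslant m}$. On the event \eqref{eq:push}, Lemma \ref{lem:crossing} gives, for $x\geqslant0$,
\[
\frac{T(x,m)}{T(0,m)}\leqslant\frac{\sE_x[e^{\theta_+R_n};R_n\geqslant m]}{\sE_0[e^{\theta_+R_n};R_n\geqslant m]}\leqslant2e^{\theta_+x+\beta_n(x)},
\]
where $\beta_n$ is taken at the parameter $\theta_+$. For $0\leqslant x\leqslant L$ we have $(\theta_+-\theta_*)x\leqslant10MsL=80M^2H$. We also have $\beta_n(x)\leqslant\Xi_s+8MH$, and $\Xi_s\leqslant MH$ is likely by Lemma \ref{lem:sup}. This proves \eqref{eq:incr} for $x\geqslant0$.

For $x\leqslant0$, either $\theta_*-10Ms\notin\Theta$ and \eqref{eq:lip} applies as before, or Step 2 can be carried out to the left of $\theta_*$. It then provides $\theta_-\geqslant\theta_*-10Ms$ such that $\sQ_0^{\theta_-}(R_n\leqslant m)\geqslant1/2$ is likely. Since $e^{\theta_-y}\one_{y\leqslant m}\preceq\one_{y\geqslant m}$, Lemma \ref{lem:crossing} gives $T(x,m)/T(0,m)\leqslant2e^{\theta_-x+\beta_n(x)}$, now with $\beta_n$ taken at $\theta_-$. We conclude in the same way.
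\end{proof}

\subsection{The lower bound}

For $\theta\in\Theta$, put $F(m)=n\Lambda(\theta)-\theta m-f_n(m)$. This function of $m$ is convex and non-negative.

\begin{lemma}\label{lem:twoends}
For all integers $m$ and $r\geqslant1$, we have $F(m)+F(m+r)\geqslant c\sqrt r-C$.
\end{lemma}

\begin{proof}
Work with the horizon $n+N$. The function $g(y)=e^{\theta y}Z_n(y)$ is increasing, and it is independent of the first $n$ rows. Hence
\[
h_{n+N}=\log\sE_0[g(R_n)]\geqslant\max_{y\in\{m,m+r\}}\big(\log T_n(0,y)+\theta y+\log Z_n(y)\big).
\]
Take expectations, using Jensen's inequality for the first $n$ rows. Since $\max(a,b)=(a+b+|a-b|)/2$, we obtain
\[
\Lambda_{n+N}-\Lambda_N\geqslant n\Lambda-\frac{F(m)+F(m+r)}2+\frac12\,\EE\big|F(m)-F(m+r)+\beta_N(r)\big| .
\]
As $\beta_N(r)$ is centred, the last expectation is at least $\EE|\beta_N(r)|/2$. The left side has lower limit at most $n\Lambda$ as $N\to\infty$. We conclude by \eqref{eq:twopoint}.
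\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Differentiability is Corollary \ref{cor:C1}. Let $(m,n)$ correspond to $(t,vt)$ through \eqref{eq:PT}. Choose $\mathcal R$ and $\delta'>0$ such that $(m\pm\delta'n)/n\in\mathcal R$ for all $v\in V$ and all large $t$. Define
\[
\tilde{\mathcal D}(l)=\mathcal J(m+l)+\mathcal J(m-l)-2\mathcal J(m),\qquad\ell=\sup\{l\in[0,\delta'n]:\tilde{\mathcal D}(l)\leqslant\sqrt l\,\}.
\]
Since $J$ and $I$ are $C^1$, both $\ell$ and $\ell_t(v)$ tend to infinity, uniformly in $v\in V$.

\smallskip
\textbf{Step 1: the two scales are comparable.} By \eqref{eq:IJ}, $\mathcal D_{t,v}$ and $\tilde{\mathcal D}$ are second differences of the same convex homogeneous function $(m,n)\mapsto nJ(m/n)$. They are taken at two points within bounded distance of each other, in two directions transversal to the ray through these points.

Subtract the tangent plane along that ray, and use homogeneity and the Lipschitz property. We find $\mathcal D_{t,v}(l)\leqslant C\tilde{\mathcal D}(Cl)+C$ for $l\leqslant ct$, and likewise with the roles exchanged. By convexity, dividing the argument by $K\geqslant1$ divides either function by at least $K$. It follows that $\ell\asymp\ell_t(v)$. Also $\mathcal J(m)=tI(v)+O(1)$.

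\smallskip
\textbf{Step 2: upper bound.} Let $\alpha_-\leqslant\alpha_+$ be the slopes of the chords of $\mathcal J$ over $[m-\ell,m]$ and $[m,m+\ell]$. Then $\alpha_+-\alpha_-=\tilde{\mathcal D}(\ell)/\ell\leqslant\ell^{-1/2}$. For $\theta\in[\alpha_-,\alpha_+]$, convexity gives
\[
|\mathcal J(y)-\mathcal J(m)-\theta(y-m)|\leqslant\sqrt\ell\qquad\text{when }|y-m|\leqslant\ell ,
\]
and the expression between the bars is non-negative for the other values of $y$. Consequently
\begin{equation}\label{eq:Gsmall}
G_{m'}(\theta)\leqslant2\sqrt\ell\qquad\text{for all }|m'-m|\leqslant\ell\text{ and }\theta\in[\alpha_-,\alpha_+].
\end{equation}
If $\ell<\delta'n$, the interval $[\alpha_-,\alpha_+]$ has length exactly $\ell^{-1/2}$. If $\ell=\delta'n$, we use instead that $G_{m'}$ vanishes at $J'(m'/n)$ and is $Cn$-Lipschitz on $\Theta$. In both cases Proposition \ref{prop:upper} applies with $H=C\sqrt\ell$, and gives
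\begin{equation}\label{eq:window}
\|\log T_n(0,m')+\mathcal J(m')\|_p\leqslant C\sqrt\ell\qquad\text{for all }|m'-m|\leqslant\ell .
\end{equation}
The case $m'=m$ is the upper bound of the theorem.

\smallskip
\textbf{Step 3: lower bound.} Take $\theta=J'(m/n)\in[\alpha_-,\alpha_+]$. Then $F(m')=G_{m'}(\theta)-f_n(m')-\mathcal J(m')$. By \eqref{eq:Gsmall} and \eqref{eq:window}, $F\leqslant C\sqrt\ell$ on $[m,m+\ell]$. As $F$ is convex and non-negative, $F(m+r)\leqslant F(m)+Cr/\sqrt\ell$ for $r\leqslant\ell$. Lemma \ref{lem:twoends} now yields
\[
2F(m)\geqslant c\sqrt r-Cr/\sqrt\ell-C .
\]
Choosing $r=\lfloor\eta\ell\rfloor$ with $\eta$ small, we get $-f_n(m)-\mathcal J(m)=F(m)\geqslant c\sqrt\ell$ for large $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:third}]
A convex function has a finite second derivative almost everywhere. At such a point $v$ of $I$, we have $\mathcal D_{t,v}(\ell)\leqslant C\ell^2/t$. So $\ell_t(v)\geqslant ct^{2/3}$, which gives (1).

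If $\lambda$ is such a point for the Legendre transform of $I$, then the corresponding $v$ is unique, and $I(v+r)-I(v)-\lambda r\geqslant cr^2$ for small $r$. So $\ell_t(v)\leqslant Ct^{2/3}$, which gives (2).

The same two computations give the ``if'' part of (3). Conversely, suppose that $\ell_t(v)\asymp t^{2/3}$. The second difference of $I$ at step $r_t=\ell_t(v)/t\asymp t^{-1/3}$ then equals $\sqrt{\ell_t(v)}/t\asymp r_t^2$. It is monotone in the step, so the estimate extends to all small $r$.
\end{proof}

\section{The correction is random}\label{sec:random}

Assume \eqref{eq:curv}, and put $\rho=(1+v)/(1-v)$ and $\theta=J'(\rho)$. By \eqref{eq:IJ}, $J$ has non-degenerate curvature at $\rho$. Lemma \ref{lem:legendre} then provides $a_1,a_2>0$ such that, for small $u$,
\begin{equation}\label{eq:quad}
a_1u^2\leqslant\Lambda(\theta+u)-\Lambda(\theta)-\rho u\leqslant a_2u^2 .
\end{equation}
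Write $\epsilon=n^{-1/3}$, $w=n^{2/3}$ and $k=\lfloor n/2\rfloor$.

Let $M\geqslant1$ be fixed and $n$ be large. For $|u|\leqslant M\epsilon$, convexity and \eqref{eq:quad} give $\delta_{\theta+u}(\epsilon)\leqslant CM\epsilon^2$. By Theorem \ref{thm:mgf},
\begin{equation}\label{eq:nearby}
\EE|h_j(\theta+u)-j\Lambda(\theta+u)|\leqslant CMn^{1/3}\qquad\text{for }j\in\{k,n\}.
\end{equation}
In this section constants do not depend on $M$, and $\beta_j$ is always taken at the parameter $\theta$.

\subsection{Short increments depend on the first half of the rows}

For integers $m$ and $r$ with $|m-\rho n|\leqslant w$ and $1\leqslant r\leqslant w$, put
\[
U=\log T_n(r,m+r)-\log T_n(0,m+r)-\theta r .
\]

\begin{lemma}\label{lem:local}
Let $M\geqslant2$, $n\geqslant n_0(M)$ and $N\geqslant k$. With probability at least $1-C/M$,
\[
|U-\beta_k(r)|+|\beta_N(r)-\beta_k(r)|\leqslant C(1+M^2\epsilon r).
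\]
\end{lemma}

\begin{proof}
For $j\in\{k,n\}$, let $\Gamma_j(g)=\log\sE_r[g(R_j)]-\log\sE_0[g(R_j)]$. By Lemma \ref{lem:crossing}, $\Gamma_j$ is monotone for the relation $\preceq$.

Put $K=\max(1,9/a_1)$, $\theta_\pm=\theta\pm KM\epsilon$, and $\Gamma^\pm=\Gamma_j(e^{\theta_\pm\,\cdot})$. Then $\Gamma^-\leqslant\theta r+\beta_j(r)\leqslant\Gamma^+$, and $\Gamma^+-\Gamma^-$ has mean $2KM\epsilon r$. So $\Gamma^+-\Gamma^-\leqslant2KM^2\epsilon r$ with probability at least $1-1/M$.

By Chernoff's bound, \eqref{eq:quad} and \eqref{eq:nearby},
\[
\sQ_0^{\theta_\pm}\big(\pm(R_j-\rho j)<2Mw\big)\leqslant\exp\big(-KM^2n^{1/3}+\mathcal E\big),\qquad\EE|\mathcal E|\leqslant CMn^{1/3},
\]
where $\sQ$ has horizon $j$. Both bounds are at most $1/2$ with probability $1-C/M$.

Let $g_\pm(y)=e^{\theta_\pm y}\,\one\{\pm(y-\rho j)\geqslant Mw\}$. We use the bound for $\theta_+$ at the starting point $0$, and the translate of the bound for $\theta_-$ at the starting point $r$. They give $\Gamma_j(g_+)\leqslant\Gamma^++\log2$ and $\Gamma_j(g_-)\geqslant\Gamma^--\log2$. Therefore, with probability at least $1-C/M$,
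\begin{equation}\label{eq:sandwich}
|\Gamma_j(g)-\theta r-\beta_j(r)|\leqslant2KM^2\epsilon r+\log2\qquad\text{whenever }g_-\preceq g\preceq g_+ .
\end{equation}
Taking $j=n$ and $g(y)=\one_{y\geqslant m+r}$ bounds $|U-\beta_n(r)|$. It remains to bound $|\beta_N(r)-\beta_k(r)|$, since we may then use this bound with $N=n$ as well.

Work with the horizon $N$. Then $\theta r+\beta_N(r)=\Gamma_k(g)$ for $g(y)=e^{\theta y}Z_k(y)$. Let $y_0=\lfloor\rho k\rfloor$ and $\beta'(y)=\log(Z_k(y)/Z_k(y_0))$. Let $q$ be the law of $R_k$ under $\sQ_0$ with horizon $k$; it is independent of $\beta'$. With horizon $N$, the law $q'$ of $R_k$ under $\sQ_0$ is proportional to $q\,e^{\beta'}$. Jensen's inequality, used twice, gives
\[
\epsilon\sum_yq'(y)|y-y_0|\leqslant\sup_y\big(\beta'(y)-\epsilon|y-y_0|\big)+\log\sum_yq(y)e^{2\epsilon|y-y_0|}-\sum_yq(y)\beta'(y).
\]
The first term on the right has mean at most $C/\epsilon$, by Lemma \ref{lem:sup}. So does the second, by \eqref{eq:quad} and \eqref{eq:nearby}. The third is centred. Hence $\EE\sum_yq'(y)|y-y_0|\leqslant Cw$, and by translation the same holds for the starting point $r$.

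By Markov's inequality, with probability $1-C/M$ the window $|R_k-\rho k|\leqslant Mw$ carries at least half of $\sE_0[g(R_k)]$ and at least half of $\sE_r[g(R_k)]$. Restricting $g$ to this window then changes $\Gamma_k(g)$ by at most $\log2$. The restricted function lies between $g_-$ and $g_+$, so \eqref{eq:sandwich} applies to it.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:variance} and Corollary \ref{cor:max}}

\begin{proof}[Proof of Theorem \ref{thm:variance}]
By \eqref{eq:curv}, we have $\ell_t(x/t)\leqslant Ct^{2/3}$ for $|x-vt|\leqslant\sqrt t$. So the upper bound on the variance follows from Theorem \ref{thm:main}. The lower bound follows from the first assertion, which we now prove.

Let $(m,n)$ be given by \eqref{eq:PT}, so that $|m-\rho n|\leqslant w$ for large $t$. Put $r=\lfloor\eta w\rfloor$, with $\eta\in(0,1)$ to be chosen. For large $r$, and $N$ large depending on $r$, the variable $\beta_N(r)$ is centred and satisfies $\EE|\beta_N(r)|\geqslant c\sqrt r$ and $\EE\beta_N(r)^2\leqslant Cr$. This follows from \eqref{eq:twopoint} and Lemma \ref{lem:variance}. By the Paley-Zygmund inequality, there is $c_1\in(0,1)$, independent of $\eta$, such that
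\[
\PP\big(\pm\beta_N(r)\geqslant c_1\sqrt r\big)\geqslant c_1 .
\]

Choose $M$ so that the exceptional probability in Lemma \ref{lem:local} is at most $c_1^2/16$. Since $\epsilon r\leqslant\sqrt{\eta r}$, we can then choose $\eta$ so that the error in that lemma is at most $c_1\sqrt r/4$ for large $n$. With these choices,
\[
\PP\big(\pm\beta_k(r)\geqslant c_1\sqrt r/2\big)\geqslant c_1/2,\qquad\PP\big(|U-\beta_k(r)|>c_1\sqrt r/4\big)\leqslant c_1^2/16 .
\]

Let $\tilde U$ and $\tilde\beta_k(r)$ be the same variables in the environment $\tilde\omega$ of Lemma \ref{lem:duality}, translated by $m+r$. That lemma gives
\[
\log T_n(0,m+r)-\log T_n(0,m)=-\tilde U-\theta r ,
\]
and hence
\[
\log T_n(r,m+r)-\log T_n(0,m)=U-\tilde U .
\]
Now $\beta_k(r)$ depends on the first $k$ rows of $\omega$, while $\tilde\beta_k(r)$ depends on the last $k$ of the rows $0,\dots,n-1$. They are therefore independent. It follows that $U-\tilde U\geqslant c_1\sqrt r/2$ with probability at least $c_1^2/4-c_1^2/8$.

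The variables $\log T_n(r,m+r)$ and $\log T_n(0,m)$ have the same law. So for every $z$,
\[
\PP\big(|\log T_n(0,m)-z|\geqslant c_1\sqrt r/4\big)\geqslant c_1^2/16 .
\]
Since $\sqrt r\asymp t^{1/3}$, this is the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:max}]
Let $\mathcal N=\lfloor e^{tI(v)}\rfloor$, $x_y=vt+yt^{1/3}$, and $A_y=\log(\mathcal NP(t,x_y))$. Given the environment, $\mathcal M_t<x_y$ has probability $(1-P(t,x_y))^{\mathcal N}$. By Theorem \ref{thm:main} and \eqref{eq:curv},
\[
\limsup_{t\to\infty}\|t^{-1/3}A_y+I'(v)y\|_2\leqslant C ,
\]
where $C$ does not depend on $y$. Since $I'(v)>0$, tightness follows.

Suppose that $(\mathcal M_t-vt)/t^{1/3}$ tends to a constant $y$ along a sequence of times, and let $\gamma>0$. With probability tending to one, $A_{y+\gamma}\leqslant0\leqslant A_{y-\gamma}$. By monotonicity, $|A_y|\leqslant A_{y-\gamma}-A_{y+\gamma}$ on this event.

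The path crossing argument of Lemma \ref{lem:crossing}, applied to walks started at $0$ and at $2$, shows that $x\mapsto\EE\log P(t,x)$ is concave on $\{-t,-t+2,\dots,t\}$. This function is bounded by $t\log(1/\kappa)$ in absolute value, so its increments near $vt$ are bounded by a constant. The non-negative variable $A_{y-\gamma}-A_{y+\gamma}$ therefore has mean at most $C\gamma t^{1/3}+C$. For small $\gamma$, Markov's inequality contradicts the first assertion of Theorem \ref{thm:variance}.
\end{proof}

\end{document}
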